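\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[The local Baker--Gammel--Wills problem]{The local Baker--Gammel--Wills problem and partial theta majorants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1961 G.~A.~Baker, J.~L.~Gammel and J.~G.~Wills conjectured that a function meromorphic in a disk is the locally uniform limit of a subsequence of its diagonal Pad\'e approximants. D.~S.~Lubinsky disproved this, and conjectured that a subsequence still converges in measure or in capacity on some neighborhood of the origin. We prove the statement about measure for every convergent power series. The convergence is geometric, and it holds pointwise outside a set of Hausdorff dimension zero. We also prove Baker's patchwork conjecture, in the form established by Lubinsky for entire functions of finite order, for all functions meromorphic in the plane. The good indices are those at which a partial theta sequence touches the sequence of Hankel determinants from above.
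\end{abstract}

\keywords{Pad\'e approximants, spurious poles, Hankel determinants, central index}
\subjclass[2020]{Primary 41A21; Secondary 30E10, 30C15}

\maketitle

\section{Introduction}

Let $f(z)=\sum_{j\ge0}a_jz^j$ have a positive radius of convergence. Its $n$th \emph{diagonal Pad\'e approximant} is $[n/n]=P/Q$, where $P$ and $Q\not\equiv0$ are polynomials of degree at most $n$ with $Qf-P=O(z^{2n+1})$. The quotient does not depend on the choice of $P$ and $Q$. We call a function holomorphic (meromorphic) in a closed disk if it is so in a neighborhood of that disk.

The approximants can have poles where $f$ has none. The conjecture of Baker, Gammel and Wills \cite{BGW} asserted that these spurious poles can always be avoided by passing to a subsequence. Counterexamples were found by Lubinsky \cite{Lu03} and V.~I.~Buslaev \cite{Bu}.

The general convergence theorems allow small exceptional sets, and they require global information about $f$. By the theorem of J.~Nuttall \cite{Nu} and Ch.~Pommerenke \cite{Po}, $[n/n]\to f$ in capacity, and hence in planar measure, if $f$ is single-valued outside a compact set of capacity zero. H.~Stahl \cite{St1} extended this to functions with branch points. If $f$ is only holomorphic in a disk, the full sequence need not converge in measure, see \cite{Lu80}, \cite{Ra}. This leaves the following question.

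\begin{problem}[local Baker--Gammel--Wills problem]\label{pb:main}
Let $f$ be holomorphic at $0$. Does some subsequence of $\{[n/n]\}$ converge to $f$ in measure on some neighborhood of $0$?
\end{problem}

A positive answer, for measure or for capacity, is conjectured in Lubinsky's survey \cite{Lu14}; see also Stahl's conjectures \cite{St2}. The closest earlier result is \cite{Lu95}, where it is shown that along a subsequence the origin attracts a zero proportion of the poles. That statement concerns disks shrinking to $0$, and it does not give convergence on a fixed disk.

For $\ga>0$ and $X\subset\bC$ let $m_\ga(X)$ be the infimum of $\sum t_i^\ga$ over all countable covers of $X$ by disks of radii $t_i$. Since $\area X\le\pi m_2(X)$, our main result solves Problem~\ref{pb:main}.

\begin{theorem}\label{th:main}
Let $f$ be holomorphic in $|z|\le1$. There exist $r\in(0,1/200]$ and an infinite set $\cN$ of positive integers such that for every $\ga>0$
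\begin{equation}\label{eq:main}
m_\ga\left\{z:\ |z|\le r,\ |f(z)-[n/n](z)|>|3z|^{2n+1}\right\}\to0,\qquad n\to\infty,\ n\in\cN.
\end{equation}
Moreover, one can arrange either that $r=1/200$ or that all the sets in \eqref{eq:main} are empty.
\end{theorem}

\begin{corollary}\label{cor:point}
For every $f$ holomorphic at $0$, a subsequence of $\{[n/n]\}$ converges to $f$ at all points of a neighborhood of $0$ outside a set of Hausdorff dimension zero.
\end{corollary}

In \cite[\S1]{Lu03} Lubinsky suggests looking for an example in which no subsequence converges, even pointwise, in any neighborhood of $0$. By Corollary~\ref{cor:point}, such a failure can always be confined to a set of dimension zero.

A second substitute for the original conjecture is Baker's \emph{patchwork conjecture} \cite{Ba}. It allows no exceptional set, but it permits finitely many subsequences, with the choice among them depending on $z$. Lubinsky \cite{Lu21} established it in the form \eqref{eq:patch} below for entire functions of finite order, and more generally under a rate condition on rational approximation. (He also treats Newton--Pad\'e approximants, which we do not consider.) We show that no growth condition is needed, and that locally the statement holds for every function.

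\begin{theorem}\label{th:patch}
Let $f$ be meromorphic in $|z|\le1$ and holomorphic at $0$. There is an infinite set $\cN$ with the following property. If $K$ is a compact subset of $|z|\le1/40$ containing no pole of $f$, then for all large $n\in\cN$ and all $z\in K$
$$\min\bigl\{|f-[n/n]|(z),\ |f-[n-1/n-1]|(z)\bigr\}\le|3z|^{2n+1}.$$
\end{theorem}

\begin{corollary}\label{cor:plane}
Let $f$ be meromorphic in $\bC$ and holomorphic at $0$. Then along some sequence of indices $n$
\begin{equation}\label{eq:patch}
\min\bigl\{|f-[n/n]|,\ |f-[n-1/n-1]|\bigr\}^{1/n}\to0
\end{equation}
uniformly on every compact set containing no pole of $f$.
\end{corollary}

Our approach has an analogue in the work of V.~Kostov and B.~Shapiro \cite{KS} on the sections of a power series, that is, on the first row of the Pad\'e table. Following J.~I.~Hutchinson \cite{Hu}, they measure a series by the scale-invariant quotients $a_n^2/(a_{n-1}a_{n+1})$. They obtain bounds for all degrees at once from a single positive extremal series. The limiting model is the partial theta function $\sum q^{n^2}x^n$, for which these quotients are constant.

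We work on the diagonal of the table. The coefficients are replaced by the Hankel determinants
$$H_n=\det(a_{i+j+1})_{i,j=0}^{n-1},\qquad H_0=1.$$
For $\si>0$ call an index $n$ \emph{central for $\si$} if
$$|H_j|\,3^{j(\si-j)}\le|H_n|\,3^{n(\si-n)}\qquad\text{for all }j\ge0.$$
In other words, a multiple of the partial theta sequence $3^{j^2}x^j$, $x=3^{-\si}$, majorizes $|H_j|$ and touches it at $j=n$. In particular $H_n\ne0$, and the Hutchinson-type inequality $|H_n|^2\ge\frac19|H_{n-1}H_{n+1}|$ holds.

The key fact is that this information about the moduli of the $H_j$ controls the denominators and the remainders. If $f$ has poles $b_1,\dots,b_d$ in $|z|\le1$, listed with multiplicities, put
\begin{equation}\label{eq:Lambda}
\Lambda(z)=\prod_{i=1}^d\max\left\{|1-z/b_i|,\ |1-z/b_i|^{-1}\right\}.
\end{equation}

\begin{proposition}\label{pr:central}
Let $f$ be as in Theorem~\ref{th:patch}, with $f(0)=0$, and let $n\ge1$ be central for some $\si>0$. Then $[n/n]=P/Q$ and $[n-1/n-1]=P^*/Q^*$, where
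$$\deg P,\deg Q\le n,\quad\deg P^*,\deg Q^*\le n-1,\quad Q(0)=1,\quad P(0)=P^*(0)=0,$$
and the remainders $E=Qf-P$, $E^*=Q^*f-P^*$ satisfy
\begin{equation}\label{eq:wr}
QE^*-Q^*E=z^{2n-1}.
\end{equation}
These polynomials depend only on $f$ and $n$. For $|z|\le1/40$ one has
\begin{equation}\label{eq:est}
|Q|\le A,\quad|E|\le A\,3^{-\si}|3z|^{2n+1},\quad|Q^*|\le A\,3^{\si-2n+1},\quad|E^*|\le A|z|^{2n-1},
\end{equation}
where $A=C\Lambda(z)e^{16\si|z|}$ and $C$ depends only on $f$.
\end{proposition}

\begin{remark}
We do not prove convergence in logarithmic capacity, and the radius $r$ in Theorem~\ref{th:main} may depend on $f$, as Problem~\ref{pb:main} allows. See \S3. The numerical constants are not optimized.
\end{remark}

\noindent\emph{Credits.} Selecting indices by a maximal term is the classical device of Wiman and Valiron. Hankel determinants were used to select subsequences of the rows of the Pad\'e table in \cite{BGS}. Identity \eqref{eq:DJ} below is the one underlying Rutishauser's qd-algorithm. The idea that a positive array of determinants should dominate the complex ones was suggested by the Perron--Frobenius argument of K.~Rietsch \cite{Ri}. The statements from \cite{Ba}, \cite{Lu14} and \cite{Lu21} are paraphrased from memory. The proofs use none of the results mentioned above, only classical facts stated where they are needed.

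\section{Proofs}

If $f$ is rational, then $[n/n]=f$ for large $n$ and the theorems are trivial. Adding a constant to $f$ adds the same constant to each $[n/n]$. We therefore assume throughout that $f(0)=0$.

We first obtain the estimates of Proposition~\ref{pr:central} for a rational function $f$ of degree less than an integer $M$. Put
$$F(x)=f(1/x)=\sum_{j\ge0}a_{j+1}x^{-j-1}.$$
For a rational function $\varphi$ regular at the poles of $F$, let $\cL(\varphi)$ be the sum of the residues of $\varphi F$ at those poles. Then $\cL(x^j)=a_{j+1}$ and $z\cL(1/(1-zx))=f(z)$. Fix a point $z\ne0$ which is not a pole of $f$. For $k\in\bZ$ define
$$H_n(k)=\det\left(\cL\bigl(x^{i+j}(1-zx)^k\bigr)\right)_{i,j=0}^{n-1},\qquad H_0(k)=1.$$
Thus $H_n(0)=H_n$. The next lemma is classical.

\begin{lemma}\label{lm:ident}
{\rm(i)} For $n\ge1$ and $k\in\bZ$
\begin{equation}\label{eq:DJ}
H_n(k)^2=H_n(k-1)H_n(k+1)-z^2H_{n+1}(k-1)H_{n-1}(k+1).
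\end{equation}

\noindent
{\rm(ii)} For $n\ge0$, both $H_n(1)$ and
$$\Pi_n=H_n(1)f(z)-z^{2n+1}H_{n+1}(-1)$$
are polynomials in $z$ of degree at most $n$ which depend only on $a_1,\dots,a_{2n}$. Their values at $z=0$ are $H_n$ and $0$. The coefficient of $z^{2n+1}$ in $H_n(1)f-\Pi_n$ is $H_{n+1}$.
\end{lemma}

\begin{proof}
Put $y=1-zx$ and $D_n^k=\det(\cL(y^{i+j+k}))_{i,j=0}^{n-1}$. The triangular change of basis from $x^i$ to $y^i$ gives $D_n^k=z^{n(n-1)}H_n(k)$. So (i) is the Desnanot--Jacobi identity $D_{n+1}^{k-1}D_{n-1}^{k+1}=D_n^{k-1}D_n^{k+1}-(D_n^k)^2$.

Let $q(x)$ be the determinant with rows $(\cL(x^{i+j}))_{j=0}^n$, $0\le i<n$, and last row $(1,x,\dots,x^n)$. Then $\cL(x^iq)=0$ for $i<n$, and column operations give $H_n(1)=z^nq(1/z)$. In the matrix defining $H_{n+1}(-1)$, subtract $z$ times row $i+1$ from row $i$, for $i=0,\dots,n-1$ in turn. We get
$$H_{n+1}(-1)=\cL\left(\frac{x^nq(x)}{1-zx}\right)=z^{-n}\cL\left(\frac{q(x)}{1-zx}\right),$$
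where the second equality uses the orthogonality of $q$. Hence
$$\Pi_n=z^{n+1}\cL\left(\frac{q(1/z)-q(x)}{1-zx}\right).$$
Since $(z^{-j}-x^j)/(1-zx)=\sum_{0\le i<j}z^{i-j}x^i$, this is a linear combination of $z,\dots,z^n$ with coefficients depending only on $a_1,\dots,a_{2n}$. Finally, $H_j(k)\to H_j$ as $z\to0$.
\end{proof}

On taking moduli, \eqref{eq:DJ} becomes an inequality which obeys a maximum principle. This is the main step of the paper.

\begin{lemma}\label{lm:max}
Let $0<|z|\le1/40$, $\si>0$ and $\mu=\max_{0\le j\le M}|H_j|3^{j(\si-j)}$. Let $\Lambda$ be the product \eqref{eq:Lambda} taken over all finite poles of the rational function $f$. Then
$$|H_n(\pm1)|\le\mu\,3^{n(n-\si)}\Lambda\,e^{8M|z|},\qquad0\le n\le M.$$
\end{lemma}

\begin{proof}
Put $\alpha=4|z|\le1/10$, $\kappa=M/\alpha$ and $p(n)=2M^2-n^2$, so that $p(n)\ge M^2$ for $0\le n\le M$. Extend the partial theta sequence to the positive array
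$$T_n(k)=3^{n(n-\si)}\,\Lambda^{|k|}\left(1+\frac{|k|}{\kappa}\right)^{p(n)},\qquad0\le n\le M,\ k\in\bZ.$$
We show that $|H_n(k)|\le\mu T_n(k)$. This suffices, since $(1+1/\kappa)^{p(n)}\le e^{2\alpha M}$.

We first check that for $1\le n\le M-1$ and $k\ne0$
\begin{equation}\label{eq:super}
\frac{T_n(k-1)T_n(k+1)}{T_n(k)^2}+|z|^2\,\frac{T_{n+1}(k-1)T_{n-1}(k+1)}{T_n(k)^2}<1.
\end{equation}
The powers of $\Lambda$ cancel. Set $s=\kappa+|k|$, so that $M/s\le\alpha$. The first term equals
$$(1-s^{-2})^{p(n)}\le\frac1{1+M^2/s^2}\le1-\frac1{1+\alpha^2}\,\frac{M^2}{s^2}.$$
We have $p(n+1)+p(n-1)-2p(n)=-2$ and $p(n-1)-p(n+1)=4n$. With $\pm$ denoting the sign of $k$, the second term therefore equals
$$9|z|^2\,\frac{\kappa^2}{s^2}\left(1\mp\frac1s\right)^{p(n+1)}\left(1\pm\frac1s\right)^{p(n-1)}\le\frac9{16}\,\frac{M^2}{s^2}\,e^{4n/s}\le\frac9{16}\,e^{4\alpha}\,\frac{M^2}{s^2}.$$
Since $\frac9{16}e^{0.4}\cdot1.01<1$, inequality \eqref{eq:super} follows.

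Next we estimate $H_n(k)$ for large $|k|$. A pole $\xi$ of $F$ of order $m$ contributes the summand $(1-z\xi)^kG_\xi(k)$ to the matrix defining $H_n(k)$. The entries of $G_\xi(k)$ are polynomials in $k$ of degree less than $m$. Its rank is at most $m$, because the residue at $\xi$ depends only on the $(m-1)$-jets of $x^i$ and $x^j$. So $H_n(k)$ is a polynomial in the quantities $(1-z\xi)^k$, whose degree in each of them is at most the order of the pole $\xi$. Its coefficients are polynomials in $k$ of degree less than $M^2$. The nonzero poles of $F$ are the reciprocals of the finite poles of $f$. Hence
$$H_n(k)=O\bigl(|k|^{M^2-1}\Lambda^{|k|}\bigr),\qquad|k|\to\infty.$$
Also $H_M(k)=0$ for all $k$, since the ranks add up to less than $M$.

It follows that $|H_n(k)|/T_n(k)\to0$ as $|k|\to\infty$. So this ratio attains its maximum $\mu'$ at some point $(n,k)$. Suppose that $\mu'>\mu$. Then $k\ne0$ by the definition of $\mu$, and $n\ne M$. Also $n\ne0$, because $H_0(k)=1\le T_0(k)$ and $\mu\ge1$. By \eqref{eq:DJ},
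$$\mu'^2\,T_n(k)^2\le\mu'^2\left(T_n(k-1)T_n(k+1)+|z|^2T_{n+1}(k-1)T_{n-1}(k+1)\right),$$
which contradicts \eqref{eq:super}.
\end{proof}

We now return to a general function $f$.

\begin{proof}[Proof of Proposition~\ref{pr:central}]
Write $f=G+g$, where $G$ is the sum of the principal parts at the poles in $|z|\le1$, and $g=\sum g_jz^j$ has $\sum|g_j|<\infty$. Let $f_N=G+\sum_{j\le N}g_jz^j$.

The $j\times j$ Hankel matrix of $G$ has rank at most $d$, and its norm grows at most exponentially in $j$. The Hankel matrices of $g$ and of its sections have norm at most $\sum|g_j|$. So for $f$, and for each $f_N$, all but $d$ singular values of the Hankel matrix are at most $\sum|g_j|$, and the others are at most exponentially large. Hence there is $c\ge1$, independent of $j$ and $N$, with
$$|H_j(f)|\le3^{cj},\qquad|H_j(f_N)|\le3^{cj}.$$
For all these functions $|H_j|3^{j(\si-j)}<1=H_0$ when $j>\si+c$. Thus central indices exist, and every index $n$ central for $\si$ satisfies
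\begin{equation}\label{eq:nsi}
n\le\si+c.
\end{equation}

Take $N=2\lceil\si+c\rceil$ and $M=N+d+1=2\si+O(1)$. Then $H_j(f_N)=H_j(f)$ for $j\le\si+c$. So the given index $n$ is also central for $f_N$, a rational function of degree less than $M$. Using the determinants of $f_N$, put
$$Q=\frac{H_n(1)}{H_n},\quad P=\frac{\Pi_n}{H_n},\quad Q^*=\frac{H_{n-1}(1)}{H_n},\quad P^*=\frac{\Pi_{n-1}}{H_n}.$$
By Lemma~\ref{lm:ident}(ii) these polynomials depend only on $a_1,\dots,a_{2n}$, have the stated degrees and values at $0$, and satisfy
$$Qf_N-P=z^{2n+1}\frac{H_{n+1}(-1)}{H_n},\qquad Q^*f_N-P^*=z^{2n-1}\frac{H_n(-1)}{H_n}.$$
Identity \eqref{eq:DJ} with $k=0$ now reads $Q^*P-QP^*=z^{2n-1}$. This is \eqref{eq:wr}, and it shows that $Q^*\not\equiv0$. Since $N\ge2n$, the two quotients are the stated Pad\'e approximants of $f$.

Apply Lemma~\ref{lm:max} to $f_N$, for which $\mu=|H_n|3^{n(\si-n)}$. We get
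$$\frac{|H_n(\pm1)|}{|H_n|}\le A_0,\quad\frac{|H_{n+1}(-1)|}{|H_n|}\le A_03^{2n+1-\si},\quad\frac{|H_{n-1}(1)|}{|H_n|}\le A_03^{\si-2n+1},$$
where $A_0=\Lambda e^{8M|z|}\le C_1\Lambda e^{16\si|z|}$. This is \eqref{eq:est} with $f_N$ in place of $f$.

Replacing $f_N$ by $f$ changes the remainders by $Q(f-f_N)$ and $Q^*(f-f_N)$, where $|f-f_N|\le C_2|z|^{N+1}$. Since $N\ge\max\{2n,\si\}$ and $|3z|\le1$, we have
$$|z|^{N+1}\le3^{-\si}|3z|^{2n+1},\qquad3^{\si-2n+1}|z|^{N+1}\le|z|^{2n-1}.$$
So these changes affect only the constant $C$. The case $z=0$ follows by continuity.
\end{proof}

From now on $f$ is not rational. Let $\nu(\si)$ be the largest index central for $\si$. If $n$ is central for $\si$ and $n'$ is central for $\si'$, multiplying the two defining inequalities gives $(n'-n)(\si'-\si)\ge0$. So $\nu$ is nondecreasing. By Kronecker's theorem, a series with $H_n=0$ for all large $n$ is rational. Hence $H_n\ne0$ for infinitely many $n$, and $\nu(\si)\to\infty$ as $\si\to\infty$.

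\begin{proof}[Proof of Theorem~\ref{th:patch}]
Let $\cN$ be the set of positive values of $\nu$, and let $n=\nu(\si)\in\cN$. At $z=0$ there is nothing to prove. Let $0<|z|\le1/40$, where $z$ is not a pole of $f$. By \eqref{eq:wr}, one of $|QE^*|$ and $|Q^*E|$ is at least $|z|^{2n-1}/2$. In the first case $|f-[n/n]|=|E/Q|$, and in the second case $|f-[n-1/n-1]|=|E^*/Q^*|$, is at most
\begin{equation}\label{eq:prod}
\frac{2|EE^*|}{|z|^{2n-1}}\le2A^2\,3^{-\si}|3z|^{2n+1}\le2C^2\Lambda(z)^2e^{-\si/4}|3z|^{2n+1}.
\end{equation}
Here we used $32/40-\log3<-1/4$. The function $\Lambda$ is bounded on $K$, and $\si\to\infty$ with $n$ by \eqref{eq:nsi}. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Let $K_j$ be the set of points of $|z|\le j$ at distance at least $1/j$ from the poles of $f$. Pad\'e approximation commutes with rescaling of $z$. Applying Theorem~\ref{th:patch} to $f(40j^2z)$, we find $n_j>n_{j-1}$ for which the left-hand side of \eqref{eq:patch} is at most $1/j$ on $K_j$.
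\end{proof}

To prove Theorem~\ref{th:main} we must get by with one approximant instead of two. We show that the denominators at two nearby central indices cannot both be small on a set of appreciable area. This requires three lemmas. We write $\|W\|_r=\max_{|z|=r}|W(z)|$.

\begin{lemma}\label{lm:res}
Let $1\le n<n'$ be central indices and $\ell=n'-n$. Let $Q,E,Q^*,E^*$ be the functions of Proposition~\ref{pr:central} for $n$, and let $\widetilde Q,\widetilde E$ be the denominator and the remainder for $n'$. Then
$$W=\frac{\widetilde QE-Q\widetilde E}{z^{2n}},\qquad B=\frac{\widetilde QE^*-Q^*\widetilde E}{z^{2n-1}}$$
are polynomials of degree at most $\ell$, and for every $r>0$
$$|H_{n'}/H_n|^{1/\ell}\le r^{-\ell}\,\|W\|_r\,\|B\|_r.$$
\end{lemma}

\begin{proof}
The numerators equal $Q\widetilde P-\widetilde QP$ and $Q^*\widetilde P-\widetilde QP^*$. Comparing their degrees with their orders of vanishing at $0$ gives the first claim, and also $W(0)=0$. By \eqref{eq:wr}, $E^*=z^{2n-1}+\cdots$, so $B(0)=1$.

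Let $u,v,u^*,v^*,\tilde u,\tilde v,w,b$ be the reversed polynomials of $Q,P,Q^*,P^*,\widetilde Q,\widetilde P,W,B$, taken with respect to the degrees $n,n,n-1,n-1,n',n',\ell,\ell$. For example, $u(x)=x^nQ(1/x)$. Then $u,\tilde u,b$ are monic and $\deg w<\ell$. We have
$$u^*v-uv^*=1,\qquad w=u\tilde v-\tilde uv,\qquad b=u^*\tilde v-\tilde uv^*,$$
and therefore
\begin{equation}\label{eq:transfer}
\tilde u=bu-wu^*,\qquad\tilde v=bv-wv^*.
\end{equation}

For a monic polynomial $u$ write $\Res(u,v)=\prod_{u(\xi)=0}v(\xi)$. The expansions of $v/u$ and $f(1/x)$ at infinity agree through $x^{-2n}$. If the zeros $\xi$ of $u$ are simple, the Hankel matrix of order $n$ equals $V^T\operatorname{diag}(v(\xi)/u'(\xi))V$, where $V$ is their Vandermonde matrix. So $H_n=\pm\Res(u,v)$, and by continuity this also holds with multiple zeros. Likewise $H_{n'}=\pm\Res(\tilde u,\tilde v)$. We claim that
\begin{equation}\label{eq:res}
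\Res(\tilde u,\tilde v)=\pm\Res(u,v)\Res(b,w).
\end{equation}
Regard $b$ (monic of degree $\ell$) and $w$ (of degree less than $\ell$) as variables, and define $\tilde u,\tilde v$ by \eqref{eq:transfer}. By continuity we may assume that $\Res(u,w)\ne0$. The relation $w=u\tilde v-\tilde uv$ gives
$$\Res(u,w)=\pm\Res(u,\tilde u)\Res(u,v),\qquad\Res(\tilde u,w)=\pm\Res(u,\tilde u)\Res(\tilde u,\tilde v).$$
The polynomials $\tilde u$ and $bu$ are monic, have equal degrees and are congruent modulo $w$. Hence $\Res(\tilde u,w)=\Res(b,w)\Res(u,w)$. Cancelling $\Res(u,\tilde u)\ne0$ proves \eqref{eq:res}.

Thus $|H_{n'}/H_n|=\prod_{b(\xi)=0}|w(\xi)|$. By the maximum principle,
$$|w(\xi)|\le r^{-\ell}\|W\|_r\max\{1,r|\xi|\}^\ell.$$
Since $B(z)=\prod(1-\xi z)$, Jensen's formula gives $\prod\max\{1,r|\xi|\}\le\|B\|_r$. The lemma follows.
\end{proof}

The next two lemmas are standard potential theory.

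\begin{lemma}\label{lm:area}
Let $W\not\equiv0$ be a polynomial of degree at most $\ell$, where $\ell\ge1$, and let $\delta>0$. Then
$$\area\left\{|z|\le r:\ |W(z)|\le\delta^\ell\|W\|_r\right\}\le9\pi r^2\delta^2.$$
\end{lemma}

\begin{proof}
We may assume that $3\delta<1$. For $|z|\le r$ we have $|W(z)|/\|W\|_r\ge\prod|z-\zeta|/(r+|\zeta|)$, the product being over the zeros of $W$. A factor with $|\zeta|>2r$ is at least $1/3$. Each of the remaining $k$ factors is at least $|z-\zeta|/(3r)$. If $k=0$, the set in question is empty. Otherwise, on that set the product of these $k$ distances is at most $(3\delta)^\ell r^k\le(3\delta r)^k$. By P\'olya's inequality, the set where a monic polynomial of degree $k$ has modulus at most $t^k$ has area at most $\pi t^2$.
\end{proof}

\begin{lemma}\label{lm:content}
Let $S_j\to\infty$, and let $Q_j$ be polynomials with $Q_j(0)=1$ and $\deg Q_j\le2S_j$. Suppose that the area of $Y_j=\{|z|\le r:|Q_j|\le e^{-S_j/2}\}$ tends to $0$. Then the sets $Z_j=\{|z|\le r/2:|Q_j|\le e^{-3S_j/4}\}$ satisfy $m_\ga(Z_j)\to0$ for every $\ga>0$.
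\end{lemma}

\begin{proof}
Since $\|Q_j\|_r\ge1$, Lemma~\ref{lm:area} gives
$$\area\{|z|\le r:\ |Q_j|\le e^{-2tS_j}\}\le9\pi r^2e^{-2t},\qquad t>0.$$
So the negative parts of $S_j^{-1}\log|Q_j|$ are bounded in $L^2$ of the disk, and their integrals over $Y_j$ tend to $0$.

Fix $\eta\in(0,r/2)$. For large $j$, the mean of $\log|Q_j|$ over every disk of radius $\eta$ centered in $|z|\le r/2$ is then at least $-0.55\,S_j$. By subharmonicity the same holds for the mean over its boundary. Let $N(z,t)$ be the number of zeros of $Q_j$ in the open disk with center $z$ and radius $t$. By Jensen's formula,
$$\int_0^\eta N(z,t)\,\frac{dt}t\ge\frac{S_j}5,\qquad z\in Z_j.$$
Hence every $z\in Z_j$ has a radius $t\le\eta$ with $N(z,t)>\frac\ga6(t/\eta)^\ga S_j$. By Vitali's covering lemma, we can choose disjoint disks of this kind whose fivefold dilates cover $Z_j$. Together they contain at most $2S_j$ zeros, so $m_\ga(Z_j)\le12(5\eta)^\ga/\ga$. As $\eta$ is arbitrary, the lemma follows.
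\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $\Lambda=1$. We distinguish two cases.

\medskip
\emph{Case 1: for some $\eps\in(0,1/2]$ there are arbitrarily large $\si$ with $\nu(\si)=\nu((1+\eps)\si)$.}

Let $n$ be this common value and put $r=\eps/100$. Use \eqref{eq:est} with the parameter $\si$ for $Q^*$, and with the parameter $(1+\eps)\si$ for $E$. For $0<|z|\le r$ and large $\si$ we get
$$\frac{|Q^*E|}{|z|^{2n-1}}\le C^2e^{64\si r}\,3^{-\eps\si}\le\frac12.$$
By \eqref{eq:wr}, $|QE^*|\ge|z|^{2n-1}/2$. So \eqref{eq:prod} bounds $|f-[n/n]|$ in the whole disk $|z|\le r$. For large $\si$ the set in \eqref{eq:main} is therefore empty.

\medskip
\emph{Case 2: for every $\eps\in(0,1/2]$ one has $\nu((1+\eps)\si)>\nu(\si)$ for all large $\si$.}

Fix an integer $J\ge2000$, and let $S_0$ be large in terms of $J$ and $f$. Put $\si_i=(1+J^{-2})^iS_0$ for $0\le i<J^2$. The indices $\nu(\si_i)$ are positive and strictly increasing, and by \eqref{eq:nsi} they are at most $3S_0$. Split them into $J$ groups of $J$ consecutive ones. In some group the indices differ by at most $3S_0/J$. Let $S\ge S_0$ be the least parameter $\si_i$ in this group. We have found $J$ distinct indices which differ by at most $3S/J$ and are central for parameters in $[S,(1+2/J)S]$.

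Put $\rho=1/100$. For all these indices, \eqref{eq:est} holds in $|z|\le\rho$ with the common constant
$$A=Ce^{0.16(1+2/J)S}.$$
For an index $n$ of the group, with denominator $Q$, let
$$Y(n)=\{|z|\le\rho:\ |Q(z)|\le e^{-S/2}\}.$$

Take two indices $n<n'$ of the group, with parameters $\si<\si'$, and use the notation of Lemma~\ref{lm:res}. By \eqref{eq:est},
$$\|B\|_\rho\le A^2+A^23^{\si-\si'}(3\rho)^{2\ell+2}\le2A^2.$$
Since $n'$ is central for $\si'$, we have $|H_{n'}/H_n|^{1/\ell}\ge3^{n+n'-\si'}\ge3^{2n-\si'}$. Lemma~\ref{lm:res} gives
$$\|W\|_\rho\ge\frac{\rho^\ell\,3^{2n-\si'}}{2A^2}.$$
On the other hand, on $Y(n)\cap Y(n')$ the estimates \eqref{eq:est} for $E$ and $\widetilde E$ give $|W|\le2e^{-S/2}A\,3^{2n-\si}$. So on this intersection
$$\frac{|W|}{\|W\|_\rho}\le4e^{-S/2}A^3\,3^{2S/J}\,100^{3S/J}\le4C^3e^{(-0.02+17/J)S}\le e^{-S/100}\le\bigl(e^{-J/300}\bigr)^\ell.$$
By Lemma~\ref{lm:area}, $\area(Y(n)\cap Y(n'))\le9\pi\rho^2e^{-J/150}$.

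The sum of the areas of the $J$ sets $Y(n)$ is at most $\pi\rho^2$ plus the sum of the areas of their pairwise intersections. Hence some index $n$ of the group satisfies
$$\area Y(n)\le\pi\rho^2\left(\frac1J+9Je^{-J/150}\right).$$
Also $n\le2S$ by \eqref{eq:nsi}.

Now let $J\to\infty$, choosing $S_0$ each time so large that the selected indices increase. Let $\cN$ be the set of these indices. By Lemma~\ref{lm:content}, the sets $Z=\{|z|\le1/200:|Q|\le e^{-3S/4}\}$ satisfy $m_\ga(Z)\to0$ for every $\ga>0$. At all other points of the disk $|z|\le1/200$ we have, for large $S$,
$$|f-[n/n]|=\frac{|E|}{|Q|}\le A\,3^{-S}e^{3S/4}|3z|^{2n+1}\le|3z|^{2n+1},$$
because $0.17+0.75<\log3$. This proves \eqref{eq:main} with $r=1/200$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:point}]
After rescaling $z$, Theorem~\ref{th:main} applies. Let $X_n$ be the set in \eqref{eq:main}, and choose increasing $n_j\in\cN$ with $m_{1/j}(X_{n_j})<2^{-j}$. The disks of the corresponding cover have radii less than $1$, so $m_\ga(X_{n_j})<2^{-j}$ whenever $\ga\ge1/j$. Hence the set of points lying in infinitely many $X_{n_j}$ has $m_\ga=0$ for every $\ga>0$. At every other point of $|z|\le r$ we have $[n_j/n_j]\to f$.
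\end{proof}

\section{Two remaining problems}

The proof gives uniform convergence near $0$ whenever the Newton polygon of the Hankel determinants has arbitrarily late corners as pronounced as those of Case~1. In Case~2 it shows that the spurious poles affect only a very small set. It does not show that their number in a fixed disk is $o(n)$, which would give convergence in capacity.

\begin{problem}
Does Problem~\ref{pb:main} have a positive answer for convergence in logarithmic capacity, or even for uniform convergence?
\end{problem}

The radius $1/40$ in Theorem~\ref{th:patch} is absolute. The radius in Theorem~\ref{th:main} depends on $f$ only through the number $\eps$ of Case~1.

\begin{problem}
Can the radius $r$ in \eqref{eq:main} be chosen independently of $f$?
\end{problem}

\end{document}
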